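\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\Q{\mathbf Q}
\newcommand\Z{\mathbf Z}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\T{\mathbf T}
\newcommand\D{\mathbf D}
\newcommand\LL{\mathbf L}
\newcommand\Qb{\overline{\Q}}
\newcommand\cG{\mathcal G}
\newcommand\cS{\mathcal S}
\newcommand\cO{\mathcal O}
\newcommand\cB{\mathcal B}
\newcommand\cP{\mathcal P}
\newcommand\g{\mathfrak g}
\newcommand\m{\mathfrak m}
\newcommand\fu{\mathfrak u}
\newcommand\fa{\mathfrak a}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ord{ord}

\title{Integral solutions of differential equations\\ on locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

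\begin{document}
\maketitle

\begin{abstract}
Using Hecke correspondences at many primes, we prove that a single solution with integral Taylor coefficients of any connection on a locally symmetric variety of higher rank is algebraic. This is the conjecture of Lam and Litt for these varieties, a strong form of the Grothendieck-Katz conjecture. Compact varieties and those of type $E_6$ and $E_7$ are included. The same holds for pullbacks of automorphic bundles to arbitrary varieties.
\end{abstract}

\section{Introduction}

This paper concerns the problem of recognizing an algebraic solution of a differential equation from the denominators of its Taylor series. The algebraicity criteria of the Chudnovskys, Andr\'e \cite{An2} and Bost \cite{Bo} solve this problem when the solution lives on a space like $\C^n$, but not when it lives on a bounded domain. We show that on a Shimura variety, Hecke correspondences make up for the boundedness of the domain.

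Let $X$ be a smooth, geometrically connected variety over a number field $K\subset\C$, and let $(V,\nabla)$ be a vector bundle on $X$ with integrable connection. For a finite place $v$ of $K$ we write $p$ for its residue characteristic, and normalize $|p|_v=1/p$. ``Almost all'' means all but finitely many.

\begin{conjecture}[Grothendieck]\label{conj:G}
If the $p$-curvature of $(V,\nabla)$ vanishes modulo almost all $v$, then $(V,\nabla)$ has finite monodromy.
\end{conjecture}

Choose $x\in X(K)$, local coordinates $t$ at $x$, and a local basis of $V$. A formal horizontal section at $x$ is then a vector of power series $\xi=\sum\xi_\alpha t^\alpha$ over $K$. We say that $\xi$ is \emph{$v$-integral to order $b$} if $|\xi_\alpha|_v\le1$ for $|\alpha|\le b$. Changing the coordinates or the basis affects this at only finitely many $v$. The following is the linear case of the conjecture of \cite{LL}. For series with coefficients in $\cO_K[1/N]$ it goes back to Andr\'e and Christol.

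\begin{conjecture}[Lam-Litt]\label{conj:LL}
Suppose that for almost all $v$ the horizontal section $\xi$ is $v$-integral to order $\omega(p)$, where $\omega(p)/p\to\infty$. Then $\xi$ is algebraic.
\end{conjecture}

If the $p$-curvature vanishes at $v$, Taylor's formula $\xi=\sum(-t)^\alpha\nabla^\alpha(e)/\alpha!$ shows that horizontal sections with integral initial value $e$ are $v$-integral to order $p^2-1$. Hence Conjecture \ref{conj:LL} implies Conjecture \ref{conj:G}. Its hypothesis is much weaker, since it involves one solution at one point.

Katz \cite{Ka1} proved Conjecture \ref{conj:G} for Picard-Fuchs equations, and Andr\'e and Bost proved it for solvable monodromy. Farb and Kisin \cite{FK} proved it for all connections on a locally symmetric variety whose factors have $\R$-rank $\ge2$ and $\Q$-rank $\ge1$. For classical groups they gave a second proof, using families of abelian varieties. Esnault and Groechenig showed that rigid connections with vanishing $p$-curvatures on projective varieties are unitary \cite{EG1}, and proved Conjecture \ref{conj:G} for their privileged local systems \cite{EG3}. Lam and Litt proved Conjecture \ref{conj:LL} for Picard-Fuchs equations when the initial value is a cycle class. We will impose no condition on the initial value or on the point.

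Let $M=\Gamma\backslash D$ be a locally symmetric variety, with its usual model over $\Qb$. Here $D$ is the Hermitian symmetric domain of a connected adjoint $\Q$-group $G$ with no $\Q$-simple factor compact over $\R$, and $\Gamma$ is a torsion-free arithmetic subgroup. If $\Gamma$ is small enough to lift to the simply connected cover of $G$, each complex representation of that cover defines a flat bundle on $M$ with regular singularities, called an \emph{automorphic bundle}. We say that $(V,\nabla)$ has \emph{automorphic origin} if, on a finite \'etale cover $X'$ of $X$, it is a direct summand of the pullback of an automorphic bundle by a $\Qb$-morphism $X'\to M$. The Gauss-Manin connections of polarized families of abelian varieties or K3 surfaces are examples.

\begin{theorem}\label{thm:main}
Let $(V,\nabla)$ have automorphic origin and let $x\in X(K)$. There is a constant $C$ such that every formal horizontal section at $x$ which is $v$-integral to order $Cp$ for almost all $v$ is algebraic.
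\end{theorem}

\begin{theorem}\label{thm:rank}
Suppose that each $\Q$-simple factor of $G$ has $\R$-rank $\ge2$. Then Conjectures \ref{conj:LL} and \ref{conj:G} hold for every $(V,\nabla)$ on $M$.
\end{theorem}

There is also a nonlinear consequence. Let $\cB$ be the fraction field of the union of the rings $\cO_{K'}[1/N][[t]]$, over all number fields $K'$ and all $N$.

\begin{theorem}\label{thm:indep}
Let $(V,\nabla)$ have automorphic origin, and let $\Theta$ be its fundamental matrix of formal solutions at $x$. Then the transcendence degree of $\cB(\Theta)$ over $\cB$ is the dimension of the Zariski closure of the monodromy group. In particular, any element of $\Qb(X)(\Theta)$ that lies in $\cB$ is an algebraic function.
\end{theorem}

These results do not settle Conjecture \ref{conj:G} in general. In particular they say nothing about non-automorphic connections on curves.

The main case of the proof is that of a Hodge generic point $x$ of a Shimura variety. We form an interpolation determinant from the jets of $\xi$ at all Hecke translates of $x$ of a given level. Using a whole fibre of a correspondence introduces no new denominators, to leading order. On the other hand, a proportion of about $1/p$ of the branches of the Hecke correspondence at $p$ are inseparable modulo $p$, and this makes the determinant highly divisible by $p$. The divergence of $\sum\log p/p$ then contradicts the product formula. No family of varieties over $M$ is needed, and in types $E_6$ and $E_7$ none is known.

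The use of Frobenius congruences at many primes in an auxiliary construction goes back to Dobrowolski \cite{Do}. For modular curves, the sum $\sum\log p/p$ also appears in the height of Hecke correspondences \cite{Au}. Our argument at special points is in the spirit of \cite{Ka1} and \cite{LL}. The one deep arithmetic input is Theorem \ref{thm:crys} below.

\section{Proof of the main theorem}

\subsection{Shimura varieties at large primes}

Let $S$ be a Shimura variety for the adjoint group $G$, of dimension $n$. We take a neat level $\mathsf K=\prod\mathsf K_p$, with $\mathsf K_\ell$ a pro-$\ell$ group for one fixed prime $\ell$. The Lie algebra $\g$ of $G$ gives a flat bundle of Lie algebras $\cG$ on $S$, with a Hodge filtration in degrees $-1,0,1$. It also gives $\Z_p$-local systems $\LL_p$. We have $\gr^{-1}\cG\cong T_S$, and a nonzero tangent vector induces a nonzero Kodaira-Spencer map $\gr^0\cG\to\gr^{-1}\cG$. A \emph{tensor bundle} is a finite direct sum of tensor powers of $\cG$.

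Each $g\in G(\mathbf A_f)$ defines a Hecke correspondence $\pi_1,\pi_2:Y\to S$. Both maps are finite \'etale, and there are canonical isomorphisms
$$\pi_1^*\cG\cong\pi_2^*\cG,\qquad \pi_1^*\LL_p[1/p]\cong\pi_2^*\LL_p[1/p].$$
The fibres of $\pi_1$ are copies of $\mathsf Kg\mathsf K/\mathsf K$. At the coset of $g'$, the lattice $\pi_2^*\LL_p$ is $\Ad(g'_p)\g_{\Z_p}$. By the theory of canonical models \cite{Mi}, all of this is defined over one number field $K$. We enlarge $K$ when convenient, and assume that the components of $S$ are geometrically connected.

Spread $S$ and $\cG$ out to a smooth scheme $\cS$ over some $\cO_K[1/N]$, with a smooth projective compactification whose boundary has relative normal crossings. We may assume that each component of $\cS$ has geometrically irreducible fibres and, by the Baily-Borel theorem, that the canonical bundle of $\cS$ is ample.

\begin{theorem}\label{thm:crys}
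For almost all $v$, the restriction of $\LL_p$ to the generic fibre of the $v$-adic completion of $\cS$ is crystalline in the sense of Faltings \cite{Fa}. The filtered flat bundle underlying its Fontaine-Laffaille module is $\cG$.
\end{theorem}

This is due to Pila, Shankar and Tsimerman \cite{PST}, using the work of Esnault-Groechenig \cite{EG2} and Diao-Lan-Liu-Zhu \cite{DLLZ}. See also \cite{BST}, and \cite{Lo} for varieties of abelian type. We use the following standard properties of Fontaine-Laffaille modules, at unramified places $v$. Write $\sigma$ for the Frobenius of $\cO_v$.

\begin{itemize}
\item[(a)] Complete $\cS$, or a smooth scheme mapping to $\cS$, along an $\cO_v$-point, and use the Frobenius lift $t\mapsto t^p$. In a basis adapted to the filtration, the horizontal Frobenius of a tensor bundle has matrix $B(t)p^a$. Here $B$ is invertible over $\cO_v[[t]]$ and $p^a$ is the diagonal matrix given by the Hodge degrees. Horizontal sections converge on open residue discs.
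\item[(b)] The $p$-curvature of $\cG$ is, up to sign, conjugate to the Frobenius pullback of the Kodaira-Spencer map (Katz's formula \cite{Ka1}). For almost all $v$ it is therefore nilpotent, and nonzero on every nonzero tangent vector.
\item[(c)] At an integral point over a possibly ramified field, the stalk of $\LL_p$ is crystalline, and its isocrystal is the fibre of $\cG$ at the reduction of the point.
\end{itemize}

A point of the special fibre is \emph{ordinary} if its Newton and Hodge polygons agree. The ordinary locus is open. On it, Frobenius identifies $\gr^{-1}\cG$ with its Frobenius pullback, so the canonical bundle is torsion there. Hence \emph{the ordinary locus contains no complete curve}.

Choose a special point on each component of $S$, with a maximal $\Q$-torus containing its Mumford-Tate group. Enlarge $K$ so that these points are rational and these tori are split. Call $p$ \emph{good} if it is large and splits completely in $K$. Then $G_{\Z_p}$ is split reductive and $\mathsf K_p=G(\Z_p)$. At each chosen point the local Galois group acts through a split torus, so the stalk of $\LL_p[1/p]$ is a sum of crystalline characters. The reduction is therefore ordinary. So for $v$ above a good prime the ordinary locus is dense. The sum of $\log p/p$ over the good primes diverges.

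\subsection{Hecke correspondences on ordinary discs}

Let $v$ lie above a good prime. Let $k$ be any algebraically closed field of characteristic $p$, and let $\Omega$ be the completed algebraic closure of $W(k)[1/p]$. For a free $\Z_p$-module $L$ of rank $n$, let $\T(L)$ be the generic fibre over $\Omega$ of the formal torus with Tate module $L$. This is an open unit polydisc, and its Kummer covers define a map $\pi_1(\T(L))\to L$. An inclusion $L\subset L'$ of finite index gives a finite \'etale isogeny $\T(L)\to\T(L')$, whose Jacobian has absolute value $[L':L]^{-1}$.

A unit on an open polydisc with trivial Kummer class is constant. Indeed it has $p^j$-th roots for all $j$, and logarithmic derivatives of units are uniformly bounded on each closed subdisc.

\begin{proposition}\label{prop:ST}
Let $\D$ be the residue disc over $\Omega$ of an ordinary point of $\cS(k)$.
\begin{itemize}
\item[(i)] There is a parabolic subgroup of $G_{\Q_p}$ with abelian unipotent radical $U$ of dimension $n$, and an isomorphism $\D\cong\T(L_1)$, such that the monodromy of $\LL_p$ on $\D$ is the exponential of the Kummer map. Here $\fu=\operatorname{Lie}U$ and $L_g=\fu\cap\Ad(g)\g_{\Z_p}$ for $g\in G(\Q_p)$.
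\item[(ii)] Let $Y$ be a Hecke correspondence at $p$. The component of $\pi_1^{-1}(\D)$ through the coset of $g$ is $\T(L_1\cap L_g)$. The map $\pi_2$ sends it to an ordinary residue disc, which can be identified with $\T(L_g)$ so that $\pi_2$ is the natural isogeny.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Over the complete local ring $W(k)[[t]]$, an ordinary crystal has a slope filtration opposite to the Hodge filtration \cite[\S1.3]{DI}. So $\LL_p$ has a filtration whose successive quotients are sums of copies of $\Z_p(1)$, $\Z_p$ and $\Z_p(-1)$. Take an element of the arithmetic fundamental group whose cyclotomic character has infinite order. Its eigenspaces form a Lie algebra grading $\g=\g_1\oplus\g_0\oplus\g_{-1}$ that splits the filtration. Hence the filtration comes from a parabolic subgroup with $\fu=\g_1$. The geometric monodromy is trivial on the graded pieces, so it has the form $\gamma\mapsto\exp X(\gamma)$ with $X(\gamma)\in L_1$.

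The middle step of the filtration is the Tate module of an ordinary $p$-divisible group \cite[Thm.~7.1]{Fa}. For $a$ in the middle graded piece, its Serre-Tate parameter $q(a):\D\to\T(L_1)$ has Kummer class $\gamma\mapsto[X(\gamma),a]$. The forms $d\log q(a)$ compute the Kodaira-Spencer map \cite{Ka2}, so their components generate the differentials of $W(k)[[t]]$.

Let $h$ be the element of the middle graded piece that acts by $-1$ on $\fu$. It is integral because $G$ is adjoint. The Kummer class of $q(h)$ is $X$. So the components of each $q(a)$ are, up to constants, products of $\Z_p$-powers of those of $q(h)$. It follows that the $n$ components of $d\log q(h)$ generate the differentials, and $q(h)$ is the required isomorphism.

(ii) The stabilizer of the coset of $g$ in $L_1$ is $L_1\cap L_g$, which gives the first statement. The component and the map $\pi_2$ are defined over a finite extension of $W(k)[1/p]$. Let $y$ be a point of the component over such an extension.

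We claim that $\pi_2(y)$ is integral. By the specialization theorem for prime-to-$p$ fundamental groups, the geometric local system $\LL_\ell$ extends to a tame local system on $\cS_{W(k)}$. This agrees with the canonical descent, since $\LL_\ell$ has no nontrivial automorphism as a local system of Lie algebras. Thus the Galois group acts trivially on the stalk at an integral point. At a point specializing to the boundary, it acts through the monodromy of a punctured disc in $S(\C)$ that tends to the boundary. That monodromy has infinite order, since otherwise the punctured disc would lift to $D$ and extend across the puncture. As $\pi_1^*\LL_\ell\cong\pi_2^*\LL_\ell$, the claim follows. By (c), the reduction of $\pi_2(y)$ is ordinary.

Now take a closed polydisc in $\T(L_1\cap L_g)$ centred at the origin. The map $\pi_2$ extends to a map from an admissible blow-up of its standard formal model to the compactification of $\cS$. The fibre of the blow-up over the origin is connected and projective. Its closed points are specializations of points $y$ as above, so it maps into the ordinary locus and is contracted. Letting the polydisc grow, we see that $\pi_2$ has image in one ordinary residue disc $\D'$.

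Apply (i) to $\D'$. Its unipotent group contains the open subgroup $\exp(L_1\cap L_g)$ of $U$, so it equals $U$, and $\D'\cong\T(L_g)$. The map $\pi_2$ has the same Kummer class as the natural isogeny, so the two differ by a translation.
\end{proof}

After conjugating by $G(\Z_p)$ we may assume that the parabolic subgroup is standard. Then $\fu$ is the weight $1$ space of a dominant cocharacter $\nu$ whose weights on $\g$ are $0,\pm1$. Let $w_G$ be the order of the Weyl group.

\begin{lemma}\label{lem:count}
A proportion at least $1/(w_Gp)$ of the cosets $g\mathsf K_p$ in $\mathsf K_p\nu(p)\mathsf K_p$ satisfy $L_g\not\subset L_1$.
\end{lemma}

\begin{proof}
The cosets are the $\mathbf F_p$-points of a flag variety of dimension $n$, so there are at most $w_Gp^n$ of them. Let $\beta$ be a simple root with $\langle\beta,\nu\rangle=1$, and put $\nu'=s_\beta\nu$. Since $\langle\beta,\nu'\rangle=-1$, we have $L_{\nu'(p)}\not\subset L_1$.

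Let $N$ be the unipotent radical of the standard Borel subgroup. The group $N(\Z_p)$ preserves $\fu$ and $L_1$, so the whole $N(\Z_p)$-orbit of $\nu'(p)\mathsf K_p$ has the required property. This orbit has $p^e$ elements, where $e=\sum_{\alpha>0}\max(0,\langle\alpha,\nu'\rangle)$. As $s_\beta$ permutes the positive roots other than $\beta$, we get $e=n-1$.
\end{proof}

\subsection{Two lemmas on jets}

The \emph{$m$-jet} of a power series in $n$ variables will mean the vector of its coefficients of order less than $m$. Put
$$J=\#\{\alpha:|\alpha|<m\},\qquad A=\sum_{|\alpha|<m}|\alpha|=\frac{n(m-1)}{n+1}J.$$
Multiplication by a unit $\epsilon$, and passage from coordinates $u$ to coordinates $t$, act on $m$-jets by block triangular matrices. Their determinants are respectively
\begin{equation}\label{eq:rules}
\epsilon(0)^J\qquad\text{and}\qquad \det(\partial u/\partial t)(0)^{A/n}.
\end{equation}

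The first lemma says that Cauchy's estimate survives on a finite cover, whether or not the cover splits, provided that we use a whole fibre.

\begin{lemma}\label{lem:cover}
Let $B$ be a closed polydisc of radius $r$ over a complete, algebraically closed non-archimedean field. Let $B'\to B$ be finite \'etale of degree $d$. Let $w_0,\dots,w_h$ be sections of a line bundle on $B'$, which we trivialize near the $d$ points above the origin. There is a constant $c$ with the following property. For all $m,\delta\ge1$ and any $dJ$ monomials of degree $\delta$ in the $w_i$, the determinant of their $m$-jets at these $d$ points has absolute value at most $c^{J\delta}r^{-dA}$.
\end{lemma}

\begin{proof}
Multiply the $w_i$ by a section of the inverse bundle that is nonzero at the $d$ points. By (\ref{eq:rules}) we may then assume that they are functions. Choose an $\cO(B)$-linear map $\lambda:\cO(B')\to\cO(B)^d$ that is an isomorphism on the fibre at the origin. It acts on $m$-jets with determinant $\det\lambda(0)^J$. As $\lambda$ is bounded, for a monomial $F$ of degree $\delta$ the coefficients of $u^\alpha$ in $\lambda(F)$ are at most $c_1^\delta r^{-|\alpha|}$. Now expand the determinant.
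\end{proof}

The second lemma takes the place of a zero estimate. It is a bound for a Seshadri constant; compare \cite{CEL}.

\begin{lemma}\label{lem:sesh}
Let $Z_1,\dots,Z_d$ be germs of complex submanifolds of $\mathbf P^h$ at distinct points $P_1,\dots,P_d$. Suppose that no $Z_j$ contains a branch at $P_j$ of an algebraic curve. Then there are pairs $(m,\delta)$, with $m/\delta$ arbitrarily large, such that the forms of degree $\delta$ surject onto $\bigoplus_j\cO_{Z_j}/\m_j^m$.
\end{lemma}

\begin{proof}
Fix an integer $b\ge1$. Let $\fa_e$ be the ideal sheaf equal to $I_{Z_j}+\m_j^{be}$ at each $P_j$, and trivial elsewhere. We claim that for each closed subvariety $X\subset\mathbf P^h$ and all large $e$, every irreducible curve $\Sigma\subset X$ satisfies
\begin{equation}\label{eq:nef}
\sum_\gamma\ord_\gamma\fa_e\le e\deg\Sigma,
\end{equation}
where $\gamma$ runs over the branches of $\Sigma$ at the points $P_j$.

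By Noetherian induction we may assume that $X$ is irreducible of dimension $s\ge1$, and that the claim holds for its proper closed subsets. By hypothesis, each germ $X\cap Z_j$ has dimension less than $s$. So the conditions $F\in I_X+I_{Z_j}+\m_j^{ba}$ are $O(a^{s-1})$ linear conditions on forms $F$ of degree $a$. For some $a$ they are satisfied by a form that is nonzero on $X$. The curves in $X\cap\{F=0\}$ are covered by induction. For the other curves, and $e\ge a$,
$$\ord_\gamma F\ge\min(\ord_\gamma I_{Z_j},\,ba\ord_\gamma\m_j)\ge(a/e)\ord_\gamma\fa_e .$$
B\'ezout's theorem now gives (\ref{eq:nef}).

Apply the claim to $X=\mathbf P^h$. On the blow-up of $\fa_e$, with exceptional divisor $\mathcal E$ and hyperplane class $H$, it says that $eH-\mathcal E$ is nef. Hence $2eH-\mathcal E$ is ample, and $H^1(\mathbf P^h,\fa_e^k(2ek))=0$ for large $k$. So the forms of degree $\delta=2ek$ surject onto $\cO/\fa_e^k$, and we may take $m=bek$.
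\end{proof}

\subsection{Hodge generic points}

Call a vector of power series $\xi$ \emph{almost integral} if, for almost all $v$,
$$|\xi_\alpha|_v\le p^{|\alpha|/p(p-1)}\qquad\text{for all }\alpha .$$
By Eisenstein's theorem, this property is preserved by algebraic changes of basis, by pullback under algebraic maps, and by polynomial maps of bundles.

\begin{proposition}\label{prop:generic}
Let $G$ be $\Q$-simple, and let $x\in S(K)$ have Mumford-Tate group $G$. Let $\xi$ be an almost integral horizontal section at $x$ of a tensor bundle $E$. Then $\xi(x)$ is $G$-invariant.
\end{proposition}

\begin{proof}
Suppose that it is not.

\medskip\noindent
{\it Step 1: The correspondence.} Choose a connected affine neighbourhood $S^0$ of $x$ with \'etale coordinates $t$, vanishing at $x$, and a basis of $E$. For each place $v$ choose $r_v\le1$ such that the closed coordinate polydisc of radius $r_v$ about $x$ embeds in $S^0$ and $\xi$ converges on it. For almost all $v$ we can take $r_v=p^{-2/p(p-1)}$. Thus
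$$c_0=\sum_v[K_v:\Q_v]\log(1/r_v)<\infty .$$
Choose a finite set $\cP$ of good primes with
\begin{equation}\label{eq:primes}
\sum_{p\in\cP}\frac{\log p}{2nw_Gp}\ge c_0+1 .
\end{equation}
We take these primes so large that $S^0$, its coordinates and basis, and the point $(x,\xi(x))$ all have good reduction at them.

For each $p\in\cP$ fix a place $v_p$ above $p$. Choose an algebraically closed field $k$ and a $W(k)$-point $(z_p,e_p)$ of the total space of $E|_{S^0}$ that lifts the generic point of the special fibre at $v_p$. The residue disc of $z_p$ is ordinary, so it determines a cocharacter $\nu_p$ as in Lemma \ref{lem:count}. Let $Y$ be the Hecke correspondence of $(\nu_p(p))_{p\in\cP}$, and let $d=\deg\pi_1$. From now on, implied constants may depend on all these choices, but not on $m$ or $\delta$.

\medskip\noindent
{\it Step 2: The determinant.} Choose a line bundle $\mathcal L$ on $S$ and sections $W_0,\dots,W_h$ of $(\cO\oplus E^\vee)\otimes\mathcal L$ that embed the total space of $E$ in $\mathbf P^h$. For $y\in\pi_1^{-1}(x)$, the Hecke isomorphism carries $\xi$ to a horizontal section near $\pi_2(y)$. Let $Z_y\subset\mathbf P^h$ be the germ of its graph.

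The points $\pi_2(y)$ are distinct, because an element of $G(\Q)$ that fixes a Hodge generic point of $D$ centralizes $G$. Moreover, no $Z_y$ contains a branch of an algebraic curve. Otherwise the section would have a finite monodromy orbit along a curve in $S$ through the Hodge generic point $\pi_2(y)$. The connected algebraic monodromy group of such a curve is a nontrivial normal $\Q$-subgroup of $G$ \cite{An1}. So it is $G$, and $\xi(x)$ would be invariant.

On the affine variety $\pi_1^{-1}(S^0)$ choose a $K$-rational section $s$ of $\pi_2^*\mathcal L^{-1}$ that is nonzero at all points above $x$. Then $w_i=s\cdot\pi_2^*W_i$ is an affine linear function on $\pi_1^*E$. Let $F_1,\dots,F_{dJ}$ be monomials of degree $\delta$. For a point $(z,e)$ of $E|_{S^0}$, let $\xi_e$ be the formal horizontal section through it. Let $\Delta(z,e)$ be the determinant of the $m$-jets of the functions $F_j(w(\xi_e))$ at the $d$ points above $z$, in the coordinates $t-t(z)$. It is defined up to sign, and $\Delta^2$ is a regular function on $E|_{S^0}$, defined over $K$.

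Put $\Delta_x=\Delta(x,\xi(x))$. By Lemma \ref{lem:sesh}, we can make $\Delta_x\ne0$ with $m/\delta$ arbitrarily large.

\medskip\noindent
{\it Step 3: A bound at every place.} We have
\begin{equation}\label{eq:all}
\log|\Delta_x|_v\le dA\log(1/r_v)+\varepsilon_v,\qquad \sum_v\varepsilon_v=O(J\delta+J\log m).
\end{equation}
For almost all $v$, the coefficients of the $w_i$ have integral Taylor series at the points above $x$. An entry of order $\alpha$ is then at most $r_v^{-|\alpha|}$, and $\varepsilon_v=0$. At the remaining finite places, Lemma \ref{lem:cover} gives $\varepsilon_v=O(J\delta)$. At an archimedean place the cover splits over the polydisc, and Cauchy's estimate gives $\varepsilon_v=O(J\delta)+\log(dJ)!$.

\medskip\noindent
{\it Step 4: A better bound at $v=v_p$.} We claim that for $p\in\cP$,
\begin{equation}\label{eq:gain}
\log|\Delta_x|_v\le-dA\,\frac{\log p}{2nw_Gp}+O(J\delta).
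\end{equation}
The function $\Delta^2$ is regular, $(x,\xi(x))$ is integral, and $(z_p,e_p)$ lifts the generic point of the irreducible special fibre. Hence $|\Delta_x|_v\le|\Delta(z_p,e_p)|$. So we may work on the ordinary disc $\D=\T(L_1)$ of $z_p$, whatever the reduction of $x$.

Write $Y$ as the composite of a correspondence $Y_p$ at $p$, followed by a correspondence $Y^p$ away from $p$. Consider a component $\T(L_1\cap L_g)$ of $Y_p$ over $\D$, and the Cartesian square of isogenies
$$\begin{array}{ccc}
\T(L_1\cap L_g)&\longrightarrow&\T(L_g)\\
\downarrow&&\downarrow\\
\T(L_1)&\longrightarrow&\T(L_1+L_g).
\end{array}$$
By Proposition \ref{prop:ST}, the top arrow is the second projection of $Y_p$, and $\T(L_g)$ is a residue disc of $S$. Let $Y'\to\T(L_g)$ be the restriction to this disc of the first projection of $Y^p$. The part of $Y$ above our component is the pullback of $Y'$, and on it $\pi_2$ factors through $Y'$.

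Horizontal sections converge on both residue discs. So the pullback of $\xi_{e_p}$ to $\T(L_1\cap L_g)$ is also the pullback of a horizontal section on $\T(L_g)$, namely the one that agrees with it at one point. Therefore the sections $\pi_2^*W_i(\xi_{e_p})$ come from sections of a line bundle on $Y'$.

Let $z'$ be the image of $z_p$ in $\T(L_1+L_g)$, and let $u$ be standard coordinates on that polydisc, centred at $z'$. Since the square is Cartesian, the points above $z_p$ in this part of $Y$ correspond to \emph{all} the points of $Y'$ above $z'$. Let $d'$ be their number. Apply Lemma \ref{lem:cover} to $Y'$ over the polydisc $|u|\le r$, where $r<1$. Then use (\ref{eq:rules}) to restore the factor $s^\delta$ and to pass from $u$ to $t$. The Jacobian has absolute value $[L_1+L_g:L_1]^{-1}$. So every maximal minor of the corresponding $d'J$ rows has absolute value at most
$$e^{O(J\delta)}\,r^{-d'A}\,[L_1+L_g:L_1]^{-d'A/n}.$$

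The index is always at least $1$. By Lemma \ref{lem:count}, it is at least $p$ for at least $d/(w_Gp)$ of the $d$ points. Laplace expansion and the ultrametric inequality give
$$\log|\Delta(z_p,e_p)|\le dA\Big(\log(1/r)-\frac{\log p}{nw_Gp}\Big)+O_r(J\delta).$$
Fixing $r$ close enough to $1$ proves (\ref{eq:gain}).

\medskip\noindent
{\it Step 5: The product formula.} Apply it to $\Delta_x^2\in K^\times$, using (\ref{eq:gain}) at the places $v_p$ and (\ref{eq:all}) elsewhere. By (\ref{eq:primes}) we obtain
$$0\le-dA+O(J\delta+J\log m).$$
Thus $m=O(\delta+\log m)$. This is false when $m/\delta$ is large.
\end{proof}

\subsection{Special points}

\begin{proposition}\label{prop:special}
Let $z\in S(K)$ be a special point, $E$ a tensor bundle and $e\in E_z$. If $e$ is killed by the $p$-curvature at $z$ modulo almost all $v$, then $e$ is $G$-invariant.
\end{proposition}

\begin{proof}
Lift $z$ to $D$, which identifies $\cG_z\otimes\C$ with $\g_\C$. Let $T\subset G$ be a maximal $\Q$-torus containing the Mumford-Tate group of $z$. Choose $\tau\in T(\Q)$ on which the roots take distinct values different from $1$. Then $\tau$ fixes the lift of $z$, so it defines a branch of a Hecke correspondence fixing $z$. This branch acts on $\cG_z$ by $\Ad\tau$. Enlarge $K$ to a Galois extension of $\Q$ that splits $T$ and over which the branch is defined. The root spaces $\g_\alpha$ are then $K$-rational. The tangent space at $z$ has a basis of eigenvectors $\partial_\alpha$ with eigenvalues $\alpha(\tau)$, where $\alpha$ runs over the set $\Phi$ of roots in $\gr^{-1}\cG_z$.

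For almost all $v$, the $p$-curvature along $\partial_\alpha$ is a derivation of $\cG_z$ modulo $v$, so it is given by an element $\psi_\alpha$ of that Lie algebra. By (b), $\psi_\alpha\ne0$. The $p$-curvature is $p$-linear and commutes with the action of $\tau$. Hence $\psi_\alpha$ is an eigenvector of $\Ad\tau$ with eigenvalue
$$\alpha(\tau)^p\equiv(\sigma_v\alpha)(\tau)\pmod v,$$
where $\sigma_v\in\operatorname{Gal}(K/\Q)$ is the Frobenius element. So $\psi_\alpha$ spans the reduction of $\g_{\sigma_v\alpha}$.

By Chebotarev's theorem, $e$ is killed by $\g_{\sigma\alpha}$ for every $\alpha\in\Phi$ and every $\sigma\in\operatorname{Gal}(K/\Q)$. These root spaces generate a subalgebra of $\g$ defined over $\Q$. Complex conjugation takes $\Phi$ to $-\Phi$, so this subalgebra contains every noncompact simple factor of $\g_\R$. It is therefore all of $\g$.
\end{proof}

The following construction removes centres. Suppose that $V$ has regular singularities, and that its algebraic monodromy group $H$ is connected and semisimple, with centre of order $c$. Decompose $V=\bigoplus V_\chi$ under the centre, and put
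$$\kappa:V\to\bigoplus_\chi\operatorname{Sym}^cV_\chi,\qquad \kappa\Big(\sum\xi_\chi\Big)=(\xi_\chi^c)_\chi .$$
A section $\xi$ is algebraic if and only if $\kappa(\xi)$ is. The target is a representation of $H^{\rm ad}$, so it embeds in a sum of tensor powers of the adjoint representation. Horizontal homomorphisms commute with extension of the ground field, so the decomposition and the embedding can be defined over $\Qb$.

\begin{proposition}\label{prop:all}
For any $G$ and any $x\in S(K)$, an almost integral horizontal section $\xi$ at $x$ of a tensor bundle is $G$-invariant.
\end{proposition}

\begin{proof}
Let $H$ be the Mumford-Tate group of $x$. Let $S'\to S$ be the corresponding map from a connected Shimura variety, and regard $x$ as a point of $S'$. Up to finite \'etale covers, $S'$ is a product of varieties $S_i$ with $\Q$-simple adjoint groups, and $x$ is Hodge generic in each of them. Restrict $\xi$ to the copy of $S_i$ through $x$, and apply $\kappa$ and Proposition \ref{prop:generic}. It follows that $\xi(x)$ is fixed by $H^{\rm der}$. After passing to a finite cover, $\xi|_{S'}$ is therefore a global algebraic horizontal section.

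Choose a special point $z\in S'$. Take a smooth connected curve $\Sigma$ mapping to $S'$, with points above $x$ and $z$; the map is constant if $S'$ is a point. Choose an affine open subset of $S$ containing the images of $x$ and $z$, with \'etale coordinates and a basis of the bundle. The $p$-curvature is given there by the matrices $\psi_i=\nabla(\partial/\partial t_i)^p$.

For almost all $v$, the coefficients of $\xi$ of order less than $p(p-1)$ are integral. Truncating and reducing, we get $\psi_i\xi\equiv0$ modulo $(v,\m_x^{p(p-2)})$. On the reduction of $\Sigma$, the components of $\psi_i\xi$ are rational functions of degree $O(p)$ that vanish to order $p(p-2)$ at a point. They are zero when $p$ is large. Proposition \ref{prop:special} now shows that $\xi(z)$ is $G$-invariant. So is its parallel transport $\xi(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may replace $X$ by a finite \'etale cover. By \cite{An1}, the connected monodromy group of $X\to M$ is normal in the derived group of the generic Mumford-Tate group. Replace $M$ by the smallest special subvariety containing the image of $X$, and then project to the factor belonging to this normal subgroup. After applying $\kappa$, we may assume that $V=f^*E$, where $E$ is a tensor bundle and $f:X\to S$ has Zariski dense monodromy in $G$. The given section is $\xi\circ f$, for a horizontal section $\xi$ of $E$ at $f(x)$. By Proposition \ref{prop:all}, it suffices to show that $\xi$ is almost integral.

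Let $t$ be coordinates on $S$ at $f(x)$, and let $u$ be coordinates on $X$ at $x$. Trivialize $\cG$, as a filtered bundle of Lie algebras, on an \'etale neighbourhood of $f(x)$. In the resulting basis of $E$, the fundamental matrix $\Theta(t)$ with $\Theta(0)=1$ takes values in $G$. The differential Galois group of $f^*\cG$ is $G$, so $\Theta\circ f$ lies in no proper closed subvariety of the image of $G$. Hence composition with $f$ is injective on the $K$-span of the entries of $\Theta$.

Choose a basis $y_1,\dots,y_s$ of this span, and multi-indices $\alpha_1,\dots,\alpha_s$, such that the coefficient of $u^{\alpha_i}$ in $y_j\circ f$ is $1$ if $i=j$ and $0$ otherwise. Put $C=\max|\alpha_i|$.

For almost all $v$, property (a) on $S$ and on $X$ gives
$$\xi=B(t)\,\eta^\sigma(t^p),\qquad \xi\circ f=B'(u)\,(\eta\circ f)^\sigma(u^p),\qquad\text{where }\eta=p^a\Theta c .$$
The matrices $B$ and $B'$ are integral and invertible. The constant vector $c$ is determined by $B(0)p^ac^\sigma=\xi(0)$. It is the same in both formulas, since $B(0)p^a=B'(0)p^a$ is the Frobenius of the fibre.

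Suppose that $\xi\circ f$ is $v$-integral to order $Cp$. Then $\eta\circ f$ is $v$-integral to order $C$. Each component of $\eta$ is a $K_v$-linear combination of the $y_j$, so it is an $\cO_v$-linear combination of them. For almost all $v$, the coefficient of $t^\alpha$ in $y_j$ lies in $\cO_v/\alpha!$. Hence $|\eta_\alpha|_v\le p^{|\alpha|/(p-1)}$. The first formula now gives $|\xi_\alpha|_v\le p^{|\alpha|/p(p-1)}$. \qed

\section{Superrigidity and algebraic independence}

\subsection{Proof of Theorem \ref{thm:rank}}

The Baily-Borel compactification of $M$ is normal, and its boundary has codimension at least $2$. By Deligne's criterion (\cite[II.4.1]{De}, \cite{An3}), every $(V,\nabla)$ on $M$ has regular singularities. By Margulis superrigidity \cite[Ch.~VIII]{Ma}, its monodromy agrees on a subgroup of finite index with an algebraic representation of the simply connected cover of $G_\C$. So $(V,\nabla)$ has automorphic origin, and Theorem \ref{thm:main} applies. \qed

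\subsection{Proof of Theorem \ref{thm:indep}}

Algebraic power series lie in $\cB$. So we may pass to a finite \'etale cover, and assume that the algebraic monodromy group $H$ is connected and semisimple. The constants of the differential field $\cB$ are $\Qb$, and $\cB(\Theta)$ is a Picard-Vessiot extension of $\cB$ whose group $H'$ is a subgroup of $H$. We must show that $H'=H$.

If not, Chevalley's theorem gives a horizontal section $\xi$ of a tensor construction on $V$ whose span is stable under $H'$ but not under $H$. As in the proof of Theorem \ref{thm:main}, we regard $\kappa(\xi)$ as a section of the pullback $f^*E$ of a tensor bundle. Its span is also stable under $H'$. After scaling we can write $\kappa(\xi)=\epsilon\eta$, where $\epsilon$ is a series with $\epsilon(0)=1$, one component of $\eta$ is $1$, and all components of $\eta$ lie in $\cB\cap\Qb[[t]]$.

A power series $a/b$ with $a,b\in\cO_K[1/N][[t]]$ has integral coefficients once we invert the lowest coefficient of $b$ in a graded monomial order. So $\eta$ is integral at almost all $v$, and it spans a rank one subconnection of $f^*E$ over $\cO_v[[t]]$. By (b), the $p$-curvature of this subconnection is nilpotent, hence zero. Its horizontal section $\kappa(\xi)$ is therefore $v$-integral to order $p^2-1$. By Theorem \ref{thm:main}, $\xi$ is algebraic. It is then fixed by the connected group $H$, a contradiction.

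Finally, $\Theta$ has transcendence degree $\dim H$ over $\Qb(X)$ as well as over $\cB$. Hence $\Qb(X)(\Theta)\cap\cB$ is algebraic over $\Qb(X)$. \qed

\end{document}
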